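\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\centerline{\bf\Large Automatic groups and contractible balls}

\bigskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize {\bf Abstract}
We study the balls of metric spaces that are quasi-isometric to an automatic group. We construct a torsion-free automatic group that is not quasi-isometric to any metric space with contractible balls, nor to any space with a geodesic combing. In particular, it is not quasi-isometric to a CAT(0) space, an injective space, the universal cover of a manifold without conjugate points, or a locally finite graph with convex balls. The obstruction is quantitative. For every $C$, we give an automatic group such that, in any space quasi-isometric to it, the cycles of dimension 1 and 2 in balls of radius $r$ cannot all be filled within radius $Cr+O(1)$. Our examples are graphs of groups with two vertex groups, $F_2\times F_2\times F_2$ and $\ZZ^3$, and four cyclic edge groups.
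}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper compares automatic groups with metric spaces whose balls are contractible. Nonpositive curvature enters group theory in two forms. The metric form asks for geodesics that satisfy a convexity inequality. It includes CAT(0) spaces, Busemann spaces, injective spaces and, more generally, spaces with a conical geodesic bicombing \cite{BrHa,DeLa}. In all these spaces, a ball contracts to its center inside itself. The coarse form asks only for a family of paths with the fellow traveler property. It includes automatic groups \cite{ECHLPT}, semihyperbolic groups \cite{AlBr}, and coarsely convex spaces \cite{FuOg}. Here the paths need not be geodesics, and a ball of radius $r$ contracts, coarsely, only inside a ball of radius $Cr$. The comparison of the two forms goes back to Gromov \cite[Section 6]{Gr} and to Alonso and Bridson \cite{AlBr}.

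There are automatic groups that do not act geometrically on CAT(0) spaces. Examples are some graph manifold groups \cite{Le} and most mapping class groups \cite{BrHa,Mo}, and a hyperbolic example was recently announced in \cite{OAI}. However, these obstructions disappear if the space is only required to be quasi-isometric to the group. Indeed, all these groups are quasi-isometric to CAT(0) spaces, by results of Kapovich and Leeb \cite{KaLe}, Petyt \cite{Pe}, and Bonk and Schramm \cite{BoSc}, respectively. Other large classes of automatic groups act on graphs that have a geodesic combing. This is the case for systolic groups \cite{JS}, Helly groups \cite{CCGHO}, and groups acting geometrically on graphs with convex balls \cite{CCG}. In the opposite direction, Bridson \cite{Br} constructed combable groups that are not bicombable, and hence not quasi-isometric to CAT(0) spaces, but his groups are not automatic.

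This leaves the following problem: \emph{can every automatic group be made nonpositively curved in the metric sense by a quasi-isometric change of metric?} We have not found an answer in the literature, even for CAT(0) spaces. We show that the answer is negative already for two very weak forms of the metric condition. No group action, properness, or dimension bound is assumed on the space.

\begin{theorem}\label{thm:main}
There exists a torsion-free automatic group $G$ with a finite $3$-dimensional classifying space such that no metric space quasi-isometric to $G$ has all its balls contractible or admits a geodesic combing.
\end{theorem}

\begin{corollary}\label{cor:main}
The group $G$ is not quasi-isometric to any of the following spaces:
\begin{enumerate}[(i)]
\item a space with a conical geodesic bicombing, in particular a CAT(0), Busemann, or injective space;
\item a complete simply connected Riemannian manifold without conjugate points;
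\item a locally finite graph that is systolic, is Helly, or has convex balls.
\end{enumerate}
\end{corollary}

In cases (i) and (ii), balls contract along geodesics. In case (iii), the normal paths form a geodesic bicombing \cite{JS,CCGHO,CCG}. Thus the corollary follows from the theorem. For the theorem, we define a group $G_k$ for every integer $k\ge 13$, as well as the notion of a space with \emph{$C$-filled balls}. The results, and the places where they are proved, are as follows:
\begin{itemize}
\item a space with contractible balls or with a geodesic combing has $1$-filled balls (Section~\ref{sec:prelim});
\item if a space quasi-isometric to $G_k$ has $C$-filled balls, then $C^3+C\ge k/6$ (Section~\ref{sec:obstruction});
\item the group $G_k$ is automatic (Section~\ref{sec:automatic}).
\end{itemize}
Since $13/6>2$, these three statements prove Theorem~\ref{thm:main} for each $G=G_k$.

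The obstruction combines two classical ideas. The first is Gersten's use of conjugacies to constrain translation lengths \cite{Ge}, which we apply to metrics that are not invariant. The second is the presence of essential cycles in the level sets of a height function on a product of trees, as in the work of Stallings \cite{St} and of Bestvina and Brady \cite{BeBr}. The relations of $G_k$ force certain level cycles in a product of two trees to be very short in every metric. A third tree serves the automaton as a counter, and it could also serve a metric to fill these cycles cheaply. We show that the branching of this tree then creates $2$-cycles that cannot be filled.

\section{Preliminaries}\label{sec:prelim}

\subsection{Balls, combings, and fillings}

Let $(Y,d)$ be a metric space, and let $B_r(y)$ be the closed ball of radius $r$ centered at $y$. A path defined on $[0,l]$ has \emph{duration} $l$, and we extend it by its endpoint to all later times. Two paths \emph{$K$-fellow travel} if they are at distance at most $K$ at every time. We say that $Y$ admits a \emph{geodesic combing} if there is a constant $K$ with the following property: for every $o\in Y$, one can choose geodesics $\gamma_p$ from $o$ to the points $p\in Y$ such that $\gamma_p$ and $\gamma_q$ always $(Kd(p,q)+K)$-fellow travel. A graph may be regarded here as its set of vertices, with geodesics defined at integer times.

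All chains have coefficients in $\ZZ/2$. For $B\subseteq Y$ and $R>0$, the \emph{Rips chain complex} $\mathcal C^R(B)$ is generated by the ordered tuples of points of $B$ of diameter at most $R$. Let $C\ge 1$. We say that $Y$ has \emph{$C$-filled balls} if for every $R$ there is an $R'$ such that, for all $y$ and $r$, every cycle of dimension $1$ or $2$ in $\mathcal C^R(B_r(y))$ is a boundary in $\mathcal C^{R'}(B_{Cr+R'}(y))$.

We will construct chain maps and chain homotopies, in dimensions at most 3, by the usual induction: the value on a simplex is a filling of a cycle determined by the values on its faces. Suppose that, in the target, cycles of bounded diameter can be filled within a bounded distance. Then the resulting map is \emph{controlled}, that is, the image of each simplex is at bounded distance from the simplex (or from its image under a given quasi-isometry). This applies to the following targets:
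\begin{itemize}
\item Rips chains, if the scale may be increased, because the complex of all tuples from a nonempty set is acyclic;
\item singular chains in a space with contractible balls;
\item cellular chains in a contractible complex with a geometric group action.
\end{itemize}

\begin{lemma}\label{lem:filled}
If all balls of $Y$ are contractible, or if $Y$ admits a geodesic combing, then $Y$ has $1$-filled balls.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cycle of dimension 1 or 2 in $\mathcal C^R(B_r(o))$.

First suppose that $Y$ admits a geodesic combing. For $t=0,1,2,\ldots$, the map $g_t(p)=\gamma_p(t)$ sends $B_r(o)$ into itself. It is constant for $t=0$ and is the identity on $B_r(o)$ for $t\ge r$. If $\sigma$ has diameter at most $R$, then $g_t(\sigma)\cup g_{t+1}(\sigma)$ has diameter at most $R'=KR+K+1$. By the prism construction, $\zeta$ is homologous in $\mathcal C^{R'}(B_r(o))$ to a cycle supported on $o$, which is a boundary.

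Now suppose that the balls are contractible. Choose a controlled chain map $\alpha$ from $\mathcal C^R(Y)$ to singular chains that is the identity on points, with control constant $R_1$. The cycle $\alpha(\zeta)$ lies in $B_{r+R_1}(o)$, so it bounds a singular chain $D$ in this ball. Subdivide barycentrically until all simplices of $D$, and all simplices of the images under $\alpha$ of the faces of $\zeta$, have diameter at most 1. Then replace each singular simplex by the tuple of its vertices. This turns $\alpha(\zeta)$ into a boundary $\zeta'$ in $\mathcal C^1(B_{r+R_1}(o))$. The chain map taking $\zeta$ to $\zeta'$ is the identity on points and has control constant $R_1$, whatever the number of subdivisions. Hence $\zeta$ and $\zeta'$ are homologous at a bounded scale in a bounded neighborhood of $\zeta$.
\end{proof}

\subsection{Automatic groups}

A group $G$ is \emph{automatic} if there is a regular language over a finite generating set that maps onto $G$ and has the following property: the paths in the Cayley graph given by any two of its words that end at distance at most 1 fellow travel, with a uniform constant \cite{ECHLPT}.

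We will use the following reformulation. Let $G$ act freely, properly, and cocompactly by isometries on a proper geodesic space $X$. Let $\Omega\subset X$ be a finite union of orbits, and let $o\in\Omega$. Consider a family of paths of bounded speed and integer duration that start at $o$ and lie in $\Omega$ at integer times. The \emph{word} of such a path $\gamma$ is the sequence of $G$-orbits of the pairs $(\gamma(t),\gamma(t+1))$. Only finitely many letters occur in these words.

\begin{lemma}\label{lem:criterion}
Suppose that the family consists of one path $\gamma_{go}$ from $o$ to $go$ for every $g\in G$, and that the words of these paths form a regular language. Suppose also that for every $h\in G$ the paths $\gamma_{go}$ and $\gamma_{gho}$ fellow travel with a constant independent of $g$. Then $G$ is automatic.
\end{lemma}

\begin{proof}
Choose an equivariant map $\pi\colon\Omega\to G$ with $\pi(o)=1$; it is a quasi-isometry. Replacing the letter $G\cdot(p,q)$ by $\pi(p)^{-1}\pi(q)$ gives the required language.
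\end{proof}

\subsection{The groups $G_k$}

Fix an integer $k\ge 13$. Let $F_a$, $F_z$, and $F_c$ be the free groups with bases $\{a,b\}$, $\{z,s\}$, and $\{c,f\}$, and let $T_a$, $T_z$, and $T_c$ be their Cayley trees. Set $P=F_a\times F_z\times F_c$. Let $A\cong\ZZ^3$ be the abelian group generated by $z_1,z_2,z_3,e$ subject to the relation $z_1z_2z_3=e^k$. We define
\[
G=G_k=\big\langle\, P,\ A,\ \tau_1,\tau_2,\tau_3\ \big|\ e=az,\quad \tau_iz\tau_i^{-1}=z_i\ \ (i=1,2,3)\,\big\rangle .
\]
This is the fundamental group of a graph of groups with two vertices and four edges. There is a homomorphism $G\to\ZZ$ that sends $z$ and all $z_i$ to $k$, sends $e$ to $3$ and $a$ to $3-k$, and kills the other generators. Therefore $\langle z\rangle$ is undistorted in $G$.

Take the product of three roses with two petals and a 3-torus, and join them by four cylinders attached along edge loops that represent the edge groups. On the side of the roses, use the loops $az$ and $z$. The result is a finite aspherical 3-complex with fundamental group $G$, so $G$ is torsion-free. We denote its universal cover by $Z$ and identify $G$ with the orbit of a vertex. The complex $Z$ contains the cube complex $\Pi=T_a\times T_z\times T_c$, whose vertex set is $P$. Each component of $Z\setminus\Pi$ is attached to $\Pi$ along a line contained in the 1-skeleton.

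\section{A metric obstruction}\label{sec:obstruction}

This section is devoted to the following inequality:

\begin{theorem}\label{thm:obstruction}
If a metric space $Y$ is quasi-isometric to $G_k$ and has $C$-filled balls, then $C^3+C\ge k/6$.
\end{theorem}

Fix a quasi-isometry $\varphi\colon Z\to Y$ and set $\delta(p,q)=d(\varphi(p),\varphi(q))$. We say that a cellular chain of $Z$ is \emph{within $r$ of $p$} if every vertex $q$ of every one of its cells satisfies $\delta(p,q)\le r$. The pseudometric $\delta$ need not be $G$-invariant. However, all constants below will be the same for all its translates $\delta(g\,\cdot,g\,\cdot)$, $g\in G$. Thus a statement about an arbitrary $g\in G$ may be proved for $g=1$.

\subsection{Fillings in the product of trees}

\begin{lemma}\label{lem:cubical}
There is a constant $E$ such that, for every $g\in G$ and every vertex $p$, the following hold:
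\begin{enumerate}[(1)]
\item a $1$-cycle of $g\Pi$ within $r$ of $p$ bounds a $2$-chain of $g\Pi$ within $Cr+E$ of $p$;
\item if the boundary of a $3$-chain $Q$ of $g\Pi$ is within $r$ of $p$, then $Q$ is within $Cr+E$ of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a controlled chain map $\alpha$ from the cellular chains of $Z$ to $\mathcal C^R(Y)$, over $\varphi$, for a suitable $R$. Let $R'$ be given by the definition of $C$-filled balls. Choose a controlled chain map $\alpha'$ from $\mathcal C^{R'}(Y)$ to cellular chains, over a quasi-inverse of $\varphi$, and a controlled homotopy $H$ between $\alpha'\alpha$ and the identity.

Let $\zeta$ be a cycle of $g\Pi$ of dimension 1 or 2 that is within $r$ of $p$. Then $\alpha(\zeta)=\partial D'$ for a Rips chain $D'$ in the ball of radius $Cr+O(1)$ centered at $\varphi(p)$. Hence $\zeta$ bounds the chain $D=\alpha'(D')+H(\zeta)$, which is within $Cr+O(1)$ of $p$.

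Consider the part of $D$ formed by the cells of one component of $Z\setminus g\Pi$. Its boundary is a cycle of positive dimension in a line, so it is zero. We may therefore delete all cells of $D$ outside $g\Pi$. This proves (1). Since $g\Pi$ is contractible and 3-dimensional, a 3-chain of $g\Pi$ is determined by its boundary, and (2) follows.
\end{proof}

\subsection{Short diamonds}

For $h\in G$, the sequence $\sup_{g\in G}\delta(g,gh^n)$ is finite and subadditive. Thus we can define
\[
\Lambda(h)=\lim_{n\to\infty}\frac1n\,\sup_{g\in G}\delta(g,gh^n).
\]
By the triangle inequality, $\Lambda$ is invariant under conjugation and $\Lambda(hh')\le\Lambda(h)+\Lambda(h')$ whenever $h$ and $h'$ commute. Also, $\Lambda(h^n)=|n|\Lambda(h)$. Since $\langle z\rangle$ is undistorted, $\Lambda(z)>0$. Rescaling $Y$ does not change $C$, so we may assume that $\Lambda(z)=1$. The relations of $G$ then give
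\begin{equation}\label{eq:short}
\Lambda(e)=\frac1k\,\Lambda(z_1z_2z_3)\le\frac3k .
\end{equation}

Let $\sigma\in\{1,-1\}$. Consider the line of $T_a$ with vertices $a^{-\sigma i}$ and $ba^{-\sigma i}$ $(i\ge0)$, and the line of $T_z$ with vertices $z^{\sigma j}$ and $sz^{\sigma j}$ $(j\ge0)$. Their product is a plane tiled by squares. Index the squares by $\ZZ^2$ so that $\square=[1,b]\times[1,s]$ has index $(0,0)$. The \emph{diamond} $\Delta^\sigma_n$ is the sum of the squares whose index $(i,j)$ satisfies $|i|+|j|\le n$. We set $L^\sigma_n=\partial\Delta^\sigma_n$. Note that every diamond contains $\square$. We regard these chains as chains of $\Pi$ at the level $1\in T_c$, and we write $\Delta^\sigma_n\times v$ and $L^\sigma_n\times v$ for their translates by $v\in F_c$.

\begin{lemma}\label{lem:diamond}
There is a nondecreasing function $\eta$ with $\limsup \eta(n)/n\le 6/k$ such that, for all $g\in G$, $\sigma$, and $n\ge 0$, the cycle $gL^\sigma_n$ is within $\eta(n)$ of $gz^{\sigma n}$.
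\end{lemma}

\begin{proof}
Every vertex of $L_n^\sigma$ is at bounded distance in $\Pi$ from one of the vertices
\[
b^{\iota}s^{\iota'}z^{\sigma n}\cdot e^{-\sigma i}=b^\iota a^{-\sigma i}\cdot s^{\iota'}z^{\sigma(n-i)},\qquad \iota,\iota'\in\{0,1\},\quad 0\le i\le n .
\]
These vertices form four progressions with step $e^{-\sigma}$, and one of the progressions starts at $z^{\sigma n}$. Two progressions with the same $\iota'$ start at adjacent vertices, and two with the same $\iota$ end at adjacent vertices. Therefore we can take
\[
\eta(n)=2\max_{i\le n}\,\sup_{g}\delta(g,ge^i)+O(1),
\]
and the estimate follows from \eqref{eq:short}.
\end{proof}

\subsection{Branching in the third tree}

The cycle $L_n^\sigma$ is short, but its fillings have to pass over the square $\square$. Thus the effect of multiplying by $z^{n}$ can be almost canceled by a move in $T_c$. The next lemma shows that we can force this move to avoid any prescribed direction.

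\begin{lemma}\label{lem:step}
There is a function $\beta(n)=C^2\eta(n)+O(1)$ with the following property. For all $g\in G$, $n\ge1$, and $x\in\{c^{\pm1},f^{\pm1}\}$, there is an element $v\in F_c$ whose reduced word does not begin with $x$ and which satisfies $\delta(g,gz^{-n}v)\le\beta(n)$.
\end{lemma}

\begin{proof}
Let $g=1$, $\Delta=\Delta^{-1}_n$, and $L=L^{-1}_n$. Choose $u\in\{c,f\}$ with $u\neq x^{\pm1}$, and set $v_i=u^i$ and $p_i=z^{-n}v_i$ for $i\in\ZZ$. By Lemmas~\ref{lem:diamond} and~\ref{lem:cubical}(1), the cycle $L\times v_i$ bounds a 2-chain $D_i$ of $\Pi$ within $C\eta(n)+E$ of $p_i$. Let $Q_i$ be the 3-chain of $\Pi$ with $\partial Q_i=D_i+\Delta\times v_i$. By Lemma~\ref{lem:cubical}(2), $Q_i$ is within a distance of $p_i$ that does not depend on $i$. Hence, for large $|i|$, it does not contain the cube $\square\times[v_0,v_1]$.

Now let $S_i=Q_i+Q_{i+1}+\Delta\times[v_i,v_{i+1}]$. For large $m$, the sum
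\[
\sum_{i=-m}^{m-1}S_i=Q_{-m}+Q_m+\Delta\times[v_{-m},v_m]
\]
contains the cube $\square\times[v_0,v_1]$. So some $S_i$ contains this cube, and in particular the vertex $1$. The boundary
\[
\partial S_i=D_i+D_{i+1}+L\times[v_i,v_{i+1}]
\]
is within $C\eta(n)+O(1)$ of $p_i$. By Lemma~\ref{lem:cubical}(2), $\delta(1,p_i)\le C^2\eta(n)+O(1)$, and we can take $v=v_i$.
\end{proof}

We have no control over the shape of the fillings $D_i$. To get around this, we iterate Lemma~\ref{lem:step} with $n$ fixed, so that each single step is negligible at the final scale.

\begin{lemma}\label{lem:iteration}
For every $n\ge1$ there is a constant $E_n$ such that, for all $g\in G$ and $m\ge1$,
\[
\delta(g,gz^{mn})\le C\big(m\beta(n)+\eta(mn)\big)+E_n .
\]
\end{lemma}

\begin{proof}
Let $g=1$ and $n_j=(m-j)n$ for $0\le j\le m$. We construct $v_0=1,v_1,\ldots,v_m\in F_c$ such that the points $p_j=z^{n_j}v_j$ satisfy $\delta(p_j,p_{j+1})\le\beta(n)$ and each $v_j$ is a prefix of $v_{j+1}$. To obtain $v_{j+1}=v_jv$, apply Lemma~\ref{lem:step} at $p_j$, taking for $x$ the inverse of the last letter of $v_j$ (or any letter if $v_j=1$). The distance from $v_j$ to $v_{j+1}$ in $T_c$ is bounded in terms of $n$, because $\varphi$ is a quasi-isometry.

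If $v_m=1$, then $p_m=1$ and $\delta(1,z^{mn})\le m\beta(n)$, so we are done. Otherwise, construct a second sequence $v'_0=1,v'_1,\ldots,v'_m$ in the same way, taking for $x$ the first letter of $v_m$ as long as $v'_j=1$. Then the geodesics $[1,v_m]$ and $[1,v'_m]$ have no common edge.

Write $\Delta_l=\Delta^{1}_l$ and $L_l=L^{1}_l$. Consider the 3-chain
\[
Q=\sum_{j=0}^{m-1}\Delta_{n_{j+1}}\times[v_j,v_{j+1}]
\]
and the chain $Q'$ defined in the same way from the second sequence.

\begin{claim}\label{claim:boundary}
The chain $\partial Q+\Delta_{mn}\times 1$ is within $m\beta(n)+\eta(mn)+E'_n$ of $z^{mn}$, where $E'_n$ does not depend on $m$. The same holds for $\partial Q'+\Delta_{mn}\times1$.
\end{claim}

\begin{proof}
The first chain equals
\[
\Delta_0\times v_m+\sum_{j=0}^{m-1}\Big((\Delta_{n_j}+\Delta_{n_{j+1}})\times v_j+L_{n_{j+1}}\times[v_j,v_{j+1}]\Big).
\]
The distance in $\Pi$ from any of its cells to one of the cycles $L_{n_j}\times v_j$ is bounded in terms of $n$. By Lemma~\ref{lem:diamond}, this cycle is within $\eta(mn)$ of $p_j$. Finally, $\delta(p_0,p_j)\le m\beta(n)$ and $p_0=z^{mn}$. The proof for $Q'$ is identical.
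\end{proof}

The terms $\Delta_{mn}\times1$ cancel in $\partial(Q+Q')$, so this boundary satisfies the bound of Claim~\ref{claim:boundary}. The product of $\square$ with the first edge of $[1,v_m]$ occurs exactly once in $Q$ and does not occur in $Q'$. Hence $Q+Q'$ contains a cube having $1$ as a vertex. Lemma~\ref{lem:cubical}(2) gives the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
In Lemma~\ref{lem:iteration}, take the supremum over $g$, divide by $mn$, and let $m\to\infty$. We obtain
\[
1=\Lambda(z)\le C\,\frac{\beta(n)}{n}+C\,\frac6k .
\]
Letting $n\to\infty$ gives $1\le(C^3+C)\cdot 6/k$.
\end{proof}

\section{Automaticity}\label{sec:automatic}

It remains to prove the following result:

\begin{theorem}\label{thm:automatic}
The group $G_k$ is automatic.
\end{theorem}

We construct paths in a tree of spaces, one vertex space at a time. In each vertex space, a rule selects the point at which the path to a given target enters. Two things must be kept bounded, however many vertex spaces are crossed: the displacement of the earlier entry points when the target moves, and the change in the arrival times. We control the first by assigning widths to the lines, and the second by a convexity property of the arrival time.

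\subsection{The model space}

Let $X$ be the Bass--Serre tree of spaces whose vertex spaces are copies of $X_P=T_a\times T_z\times T_c$ and of $X_A=A\otimes\RR$, and whose edge spaces are strips $\RR\times[0,1]$. For real $\lambda$, we write $a^\lambda$, $z^\lambda$, $c^\lambda$ for the points of the axes of $a,z,c$. The strips are attached, preserving the parameter $\lambda$, along the translates of the following \emph{standard lines}:
\begin{itemize}
\item the \emph{$z$-lines} $\lambda\mapsto(1,z^\lambda,1)$ in $X_P$ and $\lambda\mapsto\lambda z_i$ in $X_A$;
\item the \emph{$e$-lines} $\lambda\mapsto(a^\lambda,z^\lambda,1)$ in $X_P$ and $\lambda\mapsto\lambda e$ in $X_A$.
\end{itemize}
We give $X$ an invariant length metric. The action of $G$ is free, proper, and cocompact. The \emph{integral points} of $X$ are the translates of $o=(1,1,1)\in X_P$ and of $0\in X_A$. A \emph{rung} is a segment $\{\lambda\}\times[0,1]$ of a strip.

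We root the Bass--Serre tree at $X_P$. Every other vertex space $V$ has an \emph{entry strip}, which leads towards the root and is attached along the \emph{entry line} of $V$. The remaining strips of $V$ are its \emph{exit strips}, and they are attached along \emph{exit lines}. For the root, all strips are exit strips and the entry line is the standard $e$-line. We always use a translation by $G$ to identify $V$ with $X_P$ or $X_A$ in such a way that its entry line is standard.

Each strip, together with its two boundary lines, will be given a \emph{width} $\omega\in\{1,\ldots,k\}$. All $e$-lines have width 1. The \emph{grid points} of a line $\ell$ of width $\omega$ are the points $\ell(t/\omega)$, and $t\in\ZZ$ is the \emph{index} of $\ell(t/\omega)$. A point of $V$ is \emph{admissible} if it is a grid point of an exit line. In particular, all integral points are admissible. We fix the constants
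\[
N=k!,\qquad M=kN,\qquad \kappa=(k+1)M .
\]

\subsection{The rules}

Let $V$ be a vertex space whose entry line has width $\omega$. We define three functions $x,x',\nu$ on $V$, as well as the widths of the exit $z$-lines of $V$. Starting from the root, this determines all widths.

For a point $u\in T_z$, let $z^{\pi_z(u)}$ be its nearest point on the axis $z^\RR$. Let $\chi_z(u)$ be the exponent sum of $z$ in $u$, extended affinely over the edges. The functions $\pi_a$, $\chi_a$, and $\pi_c$ are defined in the same way. Points of $X_P$ are written $(w,u,v)$. We distinguish four cases.

\medskip\noindent
{\bf Case 1.} $V=X_A$ and the entry line has direction $z_1$ (for $z_2$ and $z_3$, permute the indices cyclically). We use the linear coordinates $x,x',x''$ given by the left table below, and set $\nu=|x''|$. The exit $z$-lines have width $\omega$.

\medskip\noindent
{\bf Case 2.} $V=X_A$ and the entry line is an $e$-line. We use the linear coordinates given by the right table, and set $\nu=|x''|$. The exit $z$-lines have width $k$.
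\[
\begin{array}{c|cccc}
&z_1&z_2&z_3&e\\\hline
x&\omega&-\omega&0&0\\
x'&\omega&0&-\omega&0\\
x''&0&0&k&1
\end{array}
\qquad\qquad
\begin{array}{c|cccc}
&z_1&z_2&z_3&e\\\hline
x&k&0&0&1\\
x'&0&k&0&1\\
x''&-1&0&1&0
\end{array}
\]

\medskip\noindent
{\bf Case 3.} $V=X_P$ and the entry line is an $e$-line. We set
\[
x=\pi_a(w),\qquad x'=\pi_z(u),\qquad \nu=d(a^x,w)+d(z^{x'},u)+d(1,v).
\]
The exit $z$-lines have width 1.

\medskip\noindent
{\bf Case 4.} $V=X_P$ and the entry line is a $z$-line. We set
\begin{gather*}
x=x'=\pi_c(v)+\pi_z(u)+(\omega-1)\chi_z(u)-\omega\chi_a(w),\\
\nu=d(1,w)+d(z^{x/\omega},u)+d(c^{\pi_c(v)},v).
\end{gather*}
An exit $z$-line has width $\omega$ if its projection to $T_z$ is the axis $z^\RR$, and width $\max\{\omega-1,1\}$ otherwise.

\medskip
In all four cases, the grid point of index $t$ on the entry line has $x=x'=t$ and $\nu=0$.

\begin{lemma}\label{lem:rules}
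Let $p_j$, $j\in\ZZ$, be the grid points of an exit line of $V$. Then $x(p_j)$ and $x'(p_j)$ are integer-valued affine functions of $j$ with slopes in $\{0,\pm1\}$, and $N\nu(p_j)$ is an integer-valued, convex, $M$-Lipschitz function of $j$. Moreover, one of the following holds:
\begin{enumerate}[(i)]
\item both slopes are $1$, the function $\nu(p_j)$ is constant, and the exit line has the same type ($z$ or $e$) and the same width as the entry line;
\item at most one of the two slopes is nonzero;
\item we are in Case 4, and the exit line is an $e$-line or a $z$-line of width $\omega-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Cases 1 and 2, this can be read from the tables. A line parallel to the entry line satisfies (i), and every other line satisfies (ii). The function $x''(p_j)$ is affine with slope at most $k$ in absolute value, and the denominators of its values are at most $k$.

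For Cases 3 and 4, note that distinct translates of the axis $z^\RR$ are disjoint. Hence $\pi_z$ has slope 1 on this axis and is an integer constant on each of its other translates. On the other hand, $\chi_z$ has slope 1 on all of them. The same is true for $a$. Also, $v$ is a fixed vertex along every exit line.

In Case 3, it follows that both slopes are nonzero only for an $e$-line contained in $a^\RR\times z^\RR\times\{v\}$. Such a line satisfies (i).

In Case 4, there are four possibilities. Here ``on the axis'' means that the line projects onto $z^\RR$ in $T_z$.
\begin{itemize}
\item On a $z$-line on the axis, $x$ has slope $\omega$ in the parameter $\lambda$, hence slope 1 in $j$, and (i) holds.
\item On a $z$-line off the axis, $x$ has slope $\omega-1$ in $\lambda$. If $\omega\ge2$, its slope in $j$ is 1 and (iii) holds. If $\omega=1$, then (ii) holds.
\item On an $e$-line on the axis, $x$ is constant and (ii) holds.
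\item On an $e$-line off the axis, $x$ has slope $-1$ and (iii) holds.
\end{itemize}

Finally, in Cases 3 and 4, each term of $\nu(p_j)$ is the distance in a tree between two points moving along geodesics at constant speeds, possibly zero. Such a function is convex. The sum of the terms is 3-Lipschitz in $j$, and all denominators divide $N$.
\end{proof}

\subsection{The inductive construction of the paths}

For every vertex space $V$ and every $t\in\ZZ$, we construct a path $\gamma_t$ from $o$ to the grid point of index $t$ on the entry line of $V$. All these paths will have uniformly bounded speed. We maintain the following property of the duration $\theta(t)$ of $\gamma_t$:
\begin{itemize}
\item[$(*)$] $\theta$ is integer-valued and convex. It is $2\kappa$-Lipschitz if the entry line is an $e$-line, and it is $(2\kappa-\omega M)$-Lipschitz if the entry line is a $z$-line of width $\omega$.
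\end{itemize}
For the root, $\gamma_t$ runs along the entry line and $\theta(t)=|t|$.

Suppose that the paths $\gamma_t$ have been constructed for $V$. Since their speed is bounded, $\theta(t)\to\infty$ as $|t|\to\infty$. Let $m$ be the least integer at which $\theta$ is minimal. For an admissible point $p\in V$, define its \emph{entry index} as the median
\[
\psi(p)=\med\big(x(p),x'(p),m\big).
\]
Thus $\psi(p)$ minimizes $\theta$ on the interval between $x(p)$ and $x'(p)$. The \emph{segment} of $p$ is the following path in $V$ from the grid point of index $t=\psi(p)$ to $p$. It consists of at most five \emph{moves}, each of which follows a geodesic in one coordinate.
\begin{itemize}
\item In Cases 1 and 2, move $x$ from $t$ to $x(p)$ and then $x'$ from $t$ to $x'(p)$, both at speed $1/\kappa$. Then move $x''$ from $0$ to $x''(p)$ at speed $1/N$.
\item In Case 3, move $w$ from $a^t$ to $a^{x(p)}$ and then $u$ from $z^t$ to $z^{x'(p)}$, both at speed $1/\kappa$. Then move $w$, $u$, and $v$ in turn to their final values at speed $1/N$.
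\item In Case 4, where $t=x(p)$, move $w$ from $1$ and then $u$ from $z^{t/\omega}$ to their final values at speed $1/N$. During these two moves, let $v$ slide along the axis $c^\RR$ so that $x$ remains equal to $t$. At the end of them, $v$ is the nearest point of $c^\RR$ to its final value. Then move $v$ to its final value at speed $1/N$.
\end{itemize}
Each move has integer duration, the speed of the segment is uniformly bounded, and its total duration is
\[
\rho(p)=\kappa\,|x(p)-x'(p)|+N\nu(p).
\]
We let $\gamma_p$ be the path $\gamma_{\psi(p)}$ followed by the segment of $p$.

Now let $p_j$, $j\in\ZZ$, be the grid points of an exit line. Extend $\gamma_{p_j}$ by crossing the rung of the exit strip in time 1. This defines the paths to the entry line of the next vertex space. Their durations are
\begin{equation}\label{eq:time}
\theta'(j)=\theta(\psi(p_j))+\rho(p_j)+1 .
\end{equation}

\begin{lemma}\label{lem:convex}
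The function $\theta'$ satisfies $(*)$.
\end{lemma}

\begin{proof}
It is clear that $\theta'$ is integer-valued. Extend $\theta$ affinely between consecutive integers, and set
\[
\Phi(\xi,\xi')=\min_{t\in\RR}\big(\theta(t)+\kappa|t-\xi|+\kappa|t-\xi'|\big).
\]
The function $\Phi$ is convex on $\RR^2$ and is $\kappa$-Lipschitz in each variable. Moreover,
\[
|\Phi(\xi+h,\xi'+h)-\Phi(\xi,\xi')|\le\Lip(\theta)\,|h| .
\]
Since $\theta$ is $2\kappa$-Lipschitz, the minimum is attained between $\xi$ and $\xi'$, and hence at $\med(\xi,\xi',m)$. Consequently,
\[
\theta'(j)=\Phi\big(x(p_j),x'(p_j)\big)+N\nu(p_j)+1 .
\]
By Lemma~\ref{lem:rules}, $\theta'$ is convex. We check the Lipschitz bound in the three situations of that lemma.

In (i), we have $\Lip(\theta')\le\Lip(\theta)$, and the required bound is the same as for $\theta$. In (ii), we have $\Lip(\theta')\le\kappa+M=2\kappa-kM$, which suffices for a line of any type and width. In (iii), we have $x=x'$, and so $\Lip(\theta')\le\Lip(\theta)+M\le2\kappa-(\omega-1)M$, as required.
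\end{proof}

This completes the induction. In particular, a path $\gamma_p$ is defined for every integral point $p$ of $X$.

\subsection{The fellow traveler property}

\begin{lemma}\label{lem:segments}
For every $R$ there is an $R'$ with the following property. If $p,q$ are admissible points at distance at most $R$ in a vertex space $V$, then $|\psi(p)-\psi(q)|\le R'$, $|\rho(p)-\rho(q)|\le R'$, and the segments of $p$ and $q$ $R'$-fellow travel.
\end{lemma}

\begin{proof}
The functions $x$, $x'$, $x''$, $\nu$ are uniformly Lipschitz, and the median is 1-Lipschitz. So the endpoints and the durations of corresponding moves differ by bounded amounts. In a tree, two geodesics of the same speed whose endpoints are close fellow travel. This controls every coordinate, except for $v$ while it slides in Case 4. During that time, $v$ is a uniformly Lipschitz function of $w$, $u$, and the entry index.
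\end{proof}

\begin{proposition}\label{prop:fellow}
For every $h\in G$, the paths $\gamma_{go}$ and $\gamma_{gho}$ fellow travel, and their durations differ by a bounded amount, uniformly in $g\in G$.
\end{proposition}

\begin{proof}
First let $p,q$ be admissible points at distance at most $R$ in the same vertex space $V$. The paths $\gamma_p$ and $\gamma_q$ cross the same strips. Their indices on the entry line of $V$ differ by at most $R'$. By Lemma~\ref{lem:rules}, the function $j\mapsto\psi(p_j)$ is 1-Lipschitz on every exit line. Hence their indices on \emph{every} earlier entry line also differ by at most $R'$.

By $(*)$, the two paths therefore reach each of these lines at times that differ by at most $2\kappa R'$. By Lemma~\ref{lem:segments}, their segments in each vertex space fellow travel with a constant that depends only on $R$. The same is true of their initial parts on the entry line of the root. Since the speeds are bounded, $\gamma_p$ and $\gamma_q$ fellow travel, and their durations differ by a bounded amount.

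Next let $p,q$ be integral points joined by a rung, with $q$ farther from the root. Then $q$ lies on the entry line of its vertex space, so its segment is trivial. Thus $\gamma_q$ is $\gamma_p$ followed by the rung.

Finally, $go$ and $gho$ are joined by a sequence of integral points in which any two consecutive points are in one of these two situations. The length of the sequence and the constant $R$ depend only on $h$.
\end{proof}

\subsection{Regularity}

At integer times, the points of our paths have rational coordinates with bounded denominators. So they lie in a finite union $\Omega$ of orbits, and the words of the paths are defined.

The \emph{state} of the grid point of index $t$ on an entry line consists of the following data:
\begin{itemize}
\item the oriented edge of the graph of groups that corresponds to the entry strip (or a special symbol for the root);
\item the width $\omega$ and the residue of $t$ modulo $\omega$;
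\item the increments $\theta(t)-\theta(t-1)$ and $\theta(t+1)-\theta(t)$.
\end{itemize}
By $(*)$, there are finitely many states. Translating along the entry line, we may assume that $0\le t<\omega$. The state then determines the functions $x$, $x'$, $\nu$ and the widths of the exit lines.

\begin{lemma}\label{lem:state}
Let $p$ be an admissible point of $V$.
\begin{enumerate}[(1)]
\item Whether $\psi(p)=t$ depends only on the state at $t$ and on the signs of $x(p)-t$ and $x'(p)-t$.
\item Suppose that $p=p_j$ lies on an exit line and that $\psi(p_j)=t$. Then the increments of $\theta'$ at $j$ are determined by the state at $t$, by the two numbers $\rho(p_{j\pm1})-\rho(p_j)$, and by the numbers $x(p_{j\pm1})-t$ and $x'(p_{j\pm1})-t$ truncated to $[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity, $t<m$ if and only if $\theta(t+1)<\theta(t)$, and $t>m$ if and only if $\theta(t-1)\le\theta(t)$. Thus the state determines the sign of $m-t$, which proves (1).

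In (2), the indices $\psi(p_{j\pm1})$ belong to $\{t-1,t,t+1\}$. The median commutes with truncation to $[t-1,t+1]$, so these indices are determined by the given data. The state determines the values of $\theta-\theta(t)$ on $\{t-1,t,t+1\}$. The assertion follows from \eqref{eq:time}.
\end{proof}

\begin{proposition}\label{prop:regular}
The words of the paths $\gamma_{go}$, $g\in G$, form a regular language.
\end{proposition}

\begin{proof}
We describe a nondeterministic finite automaton that generates these words. It first produces the initial part of the path, on the entry line of the root. The state at the end of this part depends only on the sign of $t$.

Suppose that the automaton has reached the grid point of index $t$ on an entry line, and that it knows the state of this point. It now produces the moves of a segment, in the prescribed order. Each move is a non-backtracking sequence of steps of fixed length in a line or a tree. The only other conditions are that certain moves stay on an axis, or begin by leaving it, and these are local conditions.

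In Case 4, the automaton must also produce the sliding of $v$ during each step. This sliding is determined by $\omega$, by the label and orientation of the edge being traversed, and by whether $u$ is still on the axis $z^\RR$. The last piece of information takes one bit, because a geodesic that leaves the axis does not return to it. The position of $v$ along $c^\RR$ is needed only modulo 1, and this is known from the orbit of the current point.

The automaton remembers this bit and the orbit of the current point. For each of the at most five moves, it also remembers the initial and the terminal portion of length $2k$, or the whole move if it is shorter than $4k$. This is a finite amount of information. We claim that it suffices at the endpoint $p$ of the moves.

The orbit of $p$, the state, and the bit determine whether $p$ is a grid point of an exit line of a given kind. They also determine the width $\omega'$ of this line and the index of $p$ modulo $\omega'$. The entry strip must not be used as an exit; this restriction applies only when all moves are trivial.

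In Cases 1--3, the numbers $x(p)-t$ and $x'(p)-t$ are the signed lengths of the first two moves, and in Case 4 they are zero. So the automaton can test whether $\psi(p)=t$, by Lemma~\ref{lem:state}(1). If this holds, then $|x(p)-x'(p)|=|x(p)-t|+|x'(p)-t|$, and each term of $\nu(p)$ is the length of one of the remaining moves.

When $p$ is replaced by a neighboring grid point of the exit line, $x$ and $x'$ change by known amounts in $\{0,\pm1\}$. The endpoints of the geodesics measured by $\nu$ move in known directions by at most $k$. The resulting change in the distance between two points of a tree depends only on the remembered portions of the geodesic between them. Hence all the data in Lemma~\ref{lem:state}(2) are available, which proves the claim.

The automaton rejects if $p$ is not admissible or if $\psi(p)\ne t$. Otherwise, it may stop if $p\in G\cdot o$. It may also cross the rung of an exit strip on which $p$ is a grid point, compute the new state, and continue. By induction on the number of strips crossed, the accepted words are exactly the words of the paths $\gamma_{go}$.
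\end{proof}

Theorem~\ref{thm:automatic} follows from Lemma~\ref{lem:criterion} and Propositions~\ref{prop:fellow} and~\ref{prop:regular}. Together with Lemma~\ref{lem:filled} and Theorem~\ref{thm:obstruction}, this finishes the proof of Theorem~\ref{thm:main}.

\begin{remark}
For a finitely generated group, consider the infimum of the constants $C$ such that some space quasi-isometric to the group has $C$-filled balls. This number is a quasi-isometry invariant. It is finite for $G_k$: by Proposition~\ref{prop:fellow}, the duration of $\gamma_{go}$ is at most linear in the length of $g$, so the prism argument of Lemma~\ref{lem:filled} applies with some constant $C$. By Theorem~\ref{thm:obstruction}, it tends to infinity with $k$. Thus no single constant works for all automatic groups, and the groups $G_k$ fall into infinitely many quasi-isometry classes.
\end{remark}

The rules of our construction depend on the position of the base point, and the proof gives only the one-sided fellow traveler property. We do not know whether the two-sided property changes the answer.

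\begin{question}
Is every biautomatic group, or every semihyperbolic group, quasi-isometric to a metric space with contractible balls?
\end{question}

\end{document}
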